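\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\ind}{\mathbb I}
\newcommand{\state}{{\sf X}}
\newcommand{\sG}{{\sf G}}
\newcommand{\sB}{{\sf B}}
\newcommand{\sC}{{\sf C}}
\newcommand{\clD}{\mathcal D}
\newcommand{\clH}{\mathcal H}
\newcommand{\clL}{\mathcal L}
\newcommand{\clQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{{\rm TV}}
\newcommand{\opn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\labelenumi}{\upshape(\roman{enumi})}

\begin{document}

\title{Discrete Spectrum for Pinned Anharmonic Chains:\\
The Hairer--Mattingly Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A chain of $N+1$ oscillators, with harmonic coupling and pinning potential
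$|q|^{2k}/2k$, $k>1$, is attached at both ends to Langevin heat baths. Let
$n=\lfloor N/2\rfloor$ and $k_*=2n/(2n-1)$. When the temperatures are equal,
the generator on $L_2$ of the Gibbs measure is shown to have:
\begin{itemize}
\item[(i)] Compact resolvent, if $k<k_*$;
\item[(ii)] A spectral gap but no compact resolvent, if $k=k_*$;
\item[(iii)] Essential spectrum at the origin, if $k>k_*$.
\end{itemize}
This trichotomy was conjectured by Hairer and Mattingly. We also prove it for
unequal temperatures, on Gibbs-weighted $L_2$ spaces, except that the gap in
(ii) is obtained only near equilibrium. The same threshold holds for crystals
of any dimension heated on two opposite faces. The range $k<k_*$ is exactly the
one in which the transition kernels are limits of finite-state hidden Markov
kernels, in the operator norm weighted by the exponential of the energy.
\end{abstract}

\section{Introduction}

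Let $\sG$ be a finite connected graph, let $N\ge2$, and place an oscillator at
each site of the product graph $\{0,\dots,N\}\times\sG$. We call
$\{l\}\times\sG$ the $l$th \emph{layer}. If $\sG$ is a single point this is a
\emph{chain}, and if $\sG$ is a box in $\mathbb Z^{d-1}$ it is a
$d$-dimensional crystal. The state $x=(q,p)$ lies in a Euclidean space
$\state$, and for a real number $k>1$ its energy is,
\[
H=1+\tfrac12|p|^2+U(q),\qquad
U(q)=\sum_i\frac{|q_i|^{2k}}{2k}+\frac12\sum_{i\sim j}(q_i-q_j)^2 ,
\]
where the last sum is over edges. Thus $(\nabla U)_i=f(q_i)-(\Delta q)_i$, where
$f(r):=|r|^{2k-2}r$ and $(\Delta q)_i:=\sum_{j\sim i}(q_j-q_i)$. Each site $b$
of $\sB:=\{0,N\}\times\sG$ is coupled to a heat bath, with friction
$\gamma_b>0$ and temperature $T_b>0$:
\begin{equation}
dq_i=p_i\,dt,\qquad
dp_i=-(\nabla U)_i\,dt+\ind_{\sB}(i)\bigl(-\gamma_ip_i\,dt
+\sqrt{2\gamma_iT_i}\,dB_i\bigr).
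\label{e:SDE}
\end{equation}
The $B_i$ are independent Brownian motions. We write $\{P^t\}$ for the
transition semigroup, $p_\sB$ for the vector of bath momenta,
$\partial_b=\partial/\partial p_b$, and $T_{\max}=\max_bT_b$. The generator is,
\[
\clD=X+\sum_{b\in\sB}\gamma_b(T_b\partial_b^2-p_b\partial_b),\qquad
X:=p\cdot\nabla_q-\nabla U\cdot\nabla_p .
\]
The largest distance from a site to $\sB$ is $n:=\lfloor N/2\rfloor$, and the
results are stated in terms of,
\[
\sigma:=1-\frac{2n(k-1)}{k},\qquad k_*:=\frac{2n}{2n-1}.
\]
Note that $\sigma$ has the sign of $k_*-k$.

\subsection{Breathers and the spectral trichotomy}

Models of this kind are well understood when the coupling grows at least as
fast as the pinning. In that case there is a unique steady state, it is
approached exponentially fast, and the resolvent or the semigroup is compact on
suitable weighted spaces \cite{EPR,EH00,EH03,RBT,Car,CEHR}. Here the pinning is
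the stronger of the two. Energy can then be stored in a \emph{breather}, a fast
oscillation of one interior site that is barely felt by the baths. See
\cite{GLM} for a recent survey.

Hairer and Mattingly \cite[Section~2]{HM} computed, formally, that a breather in
the middle of a chain loses energy at rate $H^\sigma$. By comparison with a
one-dimensional diffusion, they conjectured that the generator on $L_2$ of the
invariant measure has compact resolvent if $\sigma>0$, has a spectral gap but no
compact resolvent if $\sigma=0$, and has $0$ in its essential spectrum if
$\sigma<0$. Since the invariant measure is not explicit for unequal
temperatures, their theorems are set in the spaces,
\[
L_2^\beta:=L_2(e^{-\beta H}dx),\qquad 0<\beta<2/T_{\max}.
\]
When all $T_b=1/\beta$, this is $L_2$ of the invariant measure. They proved that
$0$ is in the essential spectrum for three oscillators with $k>2$, and for five
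or more with $k>3/2$. They also proved that the resolvent is not compact for
three oscillators with $k=2$. But $k_*=4/3$ for five oscillators, and
$k_*\downarrow1$ as $N\to\infty$, so these results do not reach the threshold.
We know of no earlier proof of compactness of the resolvent for any $k>1$.

We say there is a \emph{spectral gap} on $L_2^\beta$ if the process has a
unique invariant probability measure $\pi$, and
$\|P^tg-\pi(g)\|\le Ce^{-ct}\|g\|$ on $L_2^\beta$ for some $c>0$. A
\emph{singular sequence} for an operator is a weakly null sequence of unit
vectors whose images tend to zero in norm.

\begin{theorem}\label{t:main}
{\sc [Spectral trichotomy]}
Let $0<\beta<2/T_{\max}$, and let $\clD$ act on $L_2^\beta$.
\begin{enumerate}
\item If $k<k_*$, then $P^t$ is compact for every $t>0$. The resolvent is
compact, and there is a spectral gap.
\item If $k=k_*$, then the resolvent is not compact. For each $T>0$ there is
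$\eps>0$ such that there is a spectral gap whenever
$\max_b|T_b-T|+|\beta-1/T|\le\eps$.
\item If $k>k_*$, then $\clD$ has a singular sequence, so it is not Fredholm.
For a chain the adjoint has one as well, so $\clD$ is not semi-Fredholm; that is,
$0$ is in the essential spectrum as defined in \cite{HM}.
\end{enumerate}
\end{theorem}

\begin{proof}
Compactness of $P^t$ in (i) follows from Propositions~\ref{t:drift}
and~\ref{t:separable}, and a strongly continuous semigroup that is compact for
all $t>0$ has compact resolvent. The gaps in (i) and (ii) follow from
Proposition~\ref{t:ergodic}, combined in the second case with
Proposition~\ref{t:critical}. The remaining assertions are contained in
Proposition~\ref{t:modes}.
\end{proof}

In particular, at equal temperatures the conjecture holds as stated, for every
length and every real $k>1$.

\subsection{Drift and separability}

Our approach to compactness is that of Kontoyiannis and Meyn \cite{KM}; see also
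\cite{KM05,Wu}. It rests on the nonlinear generator,
\[
\clH(V):=e^{-V}\clD e^V=\clD V+\sum_b\gamma_bT_b(\partial_bV)^2 ,
\]
which we apply to $C^1$ functions with continuous second derivatives in $p_\sB$.
It\^o's formula is valid for these. The Donsker--Varadhan drift condition asks
for a continuous $W\ge1$ tending to infinity, a compact set $K$, and
$\delta>0$, such that,
\begin{equation}
\clH(V)\le-\delta W+\delta^{-1}\ind_K .
\tag{DV3}
\end{equation}
For $v\ge1$, let $L_\infty^v$ be the space of measurable functions with norm
$\|g\|_v=\sup|g|/v$. Write $\opn{\cdot}_v$ for the operator norm, and
$\|\nu\|_v=|\nu|(v)$ for measures. We call a kernel \emph{$v$-separable} if it is
a $\opn{\cdot}_v$-limit of kernels of the form,
\begin{equation}
\textstyle\sum_{i=0}^m\ind_{C_i}(x)\,\nu_i(dy),
\label{e:HMM}
\end{equation}
where the $C_i$ partition $\state$ and the $\nu_i$ are compactly supported
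probability measures. A Markov chain with kernel \eqref{e:HMM} is a finite-state
hidden Markov model, the hidden state being the index of the previous cell.

The idea in \cite{KM} is that an unbounded $W$ makes the complement of a large
compact set negligible in the weighted norm, while on that set the kernel is
close to one of finite rank. For diffusions with a continuous transition
density, they show in this way that (DV3) is equivalent to separability of the
resolvent, and that it forces the spectrum to be discrete. For the process
\eqref{e:SDE} we can say exactly when this happens.

\begin{theorem}\label{t:DV}
{\sc [$k<k_*$ $\Leftrightarrow$ (DV3) $\Leftrightarrow$ Separability]}
Let $0<\theta<1/T_{\max}$ and $v=e^{\theta H}$. The following are equivalent:
\begin{enumerate}
\item $k<k_*$;
\item Condition {\rm (DV3)} holds for some $V$ with $V-\theta H$ bounded;
\item $P^t$ is $v$-separable for every $t>0$.
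\end{enumerate}
In this case there is a unique invariant probability measure $\pi$, it satisfies
$\pi(v)<\infty$, and $\opn{P^t-1\otimes\pi}_v\le Ce^{-ct}$ for some $c>0$.
\end{theorem}

\begin{proof}
Proposition~\ref{t:drift} gives (i) $\Rightarrow$ (ii), and
Proposition~\ref{t:separable} gives (ii) $\Rightarrow$ (iii). Under (iii),
Proposition~\ref{t:separable} shows that each $P^t$, $t>0$, is compact on
$L_2^{2\theta}$. The resolvent is then compact, which
Proposition~\ref{t:modes} excludes for $k\ge k_*$. The last assertion follows
from Proposition~\ref{t:ergodic}.
\end{proof}

So exponential ergodicity, at arbitrary temperatures, does not require the
condition of \cite{RBT,CEHR} that the coupling dominate the pinning.

To verify (DV3) we must show that \emph{no} state of high energy dissipates
more slowly than the breather. This is done by an observability estimate for the
Hamiltonian flow, which is insensitive to how the energy is distributed and uses
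only one derivative of $f$. Its proof by compactness is in the spirit of the
scaling argument of \cite{RBT}. Related deterministic questions for damped
chains are studied in \cite{CEW,DLS}.

\subsection{Extensions}

Two questions about unequal temperatures are not answered here. The first is
whether the gap at $k=k_*$ persists far from equilibrium. The second is whether
$L_2^\beta$ can be replaced by $L_2(\pi)$. This is not automatic even for
$k<k_*$, because for non-reversible processes a gap in $L_\infty^v$ need not
give one in $L_2(\pi)$ \cite{KM12}.

\medskip

Section~\ref{s:drift} contains the observability estimate and the proof of
(DV3). Section~\ref{s:sep} deduces compactness and treats the critical exponent.
Section~\ref{s:breather} constructs approximate eigenfunctions for $k\ge k_*$.
Two regularity statements are proved in the Appendix. The letters $c,C$ denote
positive constants that may change from line to line.

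\section{Observability and Drift}\label{s:drift}

\subsection{The Hamiltonian flow}

The highest frequency present at a given energy is of the order of
$\lambda:=H^{(k-1)/2k}\ge1$. Indeed,
\begin{equation}
|p|\le CH^{1/2},\qquad|\nabla U|\le C\lambda H^{1/2},\qquad
\|\nabla^2U\|\le C\lambda^2 .
\label{e:size}
\end{equation}
Let $\varphi^s$ be the flow of $\lambda^{-1}X$. It is $C^1$, and it preserves
$H$ and $\lambda$. Define,
\[
m(x):=\max_i\ \lambda(x)^{-2\,{\rm dist}(i,\sB)}\,
\bigl\|s\mapsto p_i(\varphi^sx)\bigr\|_{C^1[0,1]} .
\]

\begin{proposition}\label{t:observe}
For every $k>1$:
\begin{enumerate}
\item $m\ge cH^{\sigma/2}$ on $\{H\ge2\}$.
\item For each $\delta>0$ there is $c_\delta>0$ such that, for all $x$, the set
$\{s\in[0,1]:|p_\sB(\varphi^sx)|<c_\delta m(x)\}$ has Lebesgue measure at most
$\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $q\cdot\nabla U\ge c|q|^{2k}$, we have
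$|p|+\lambda^{-1}|\nabla U|\ge cH^{1/2}$ on $\{H\ge2\}$. Along the flow
$p'=-\lambda^{-1}\nabla U$, so $m\ge c\lambda^{-2n}H^{1/2}=cH^{\sigma/2}$. This
is (i).

Differentiating again gives the linear equation
$\lambda^2p''=-\nabla^2U(q)\,p$. Let $p^l\in\R^\sG$ be the momenta in layer $l$,
and set $u^l=\lambda^{-2l}p^l$. Then,
\begin{equation}
(u^l)''=c^l(s)\,u^l+u^{l+1}+\kappa\,u^{l-1},\qquad 0\le l\le N,
\label{e:linear}
\end{equation}
where $u^{-1}=u^{N+1}=0$, $\kappa=\lambda^{-4}\in[0,1]$, and by \eqref{e:size}
the matrices $c^l(s)$ are bounded by a fixed constant. We claim there is
$c_\delta>0$ such that, for every solution of every system of this form, the set
$\{|u^0|<c_\delta\|u\|_{C^1}\}$ has measure at most $\delta$. This claim and its
mirror image for layer $N$ give (ii), since $m$ is at most the larger of the two
norms $\|u\|_{C^1}$.

If the claim fails, there are solutions $u_j$ with $\|u_j\|_{C^1}=1$ such that
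$|u_j^0|<1/j$ on sets of measure greater than $\delta$. Their second derivatives
are bounded. Along a subsequence, $u_j\to u$ in $C^1$, the numbers $\kappa$
converge, and the matrices converge weakly$^*$ in $L_\infty$. The limit is a
nonzero $W^{2,\infty}$ solution of a system \eqref{e:linear}, and $u^0=0$ on a
set $Z$ of measure at least $\delta$. The derivative of a Lipschitz function
vanishes almost everywhere on its zero set. Hence $(u^0)'=(u^0)''=0$ a.e.\ on
$Z$, and \eqref{e:linear} gives $u^1=0$ a.e.\ on $Z$. Repeating this for each
layer, we find a point where $u=u'=0$. Then $u\equiv0$, a contradiction.
\end{proof}

\subsection{Time averages}

We pass from the flow to the generator by the usual corrector of averaging
theory. Let $\ell$ be either the constant $1$ or the function $\lambda$, and
put,
\begin{equation}
G:=\ell\bigl(1-e^{-|p_\sB|^2/\ell}\bigr),\qquad
\bar G:=\int_0^1G\circ\varphi^s\,ds,\qquad
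M:=\frac1\lambda\int_0^1(1-s)\,G\circ\varphi^s\,ds .
\label{e:GM}
\end{equation}
For a tangent vector $h=(h_q,h_p)$ at $x$, write
$|h|_*=\lambda(x)|h_q|+|h_p|$.

\begin{lemma}\label{t:average}
For $0\le s\le1$ we have $|D\varphi^s h|_*\le C|h|_*$. The function $M$ is
$C^1$, $0\le M\le1$, and,
\[
XM=\bar G-G,\qquad
|\nabla_p\bar G|+\lambda|\nabla_pM|+|\nabla_qM|\le C\bar G^{1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{e:size}, $|(D\log\lambda)h|\le CH^{-1/2}|h|_*$ and
$|X|_*\le C\lambda H^{1/2}$. The map $\varphi^s$ is the flow of $X$ at time
$s/\lambda(x)$. At a fixed time $t\le1/\lambda$, the derivative of the flow of
$X$ is bounded in the norm $|\cdot|_*$ by Gronwall's inequality. The dependence
of the time on $x$ adds the term $s\,(D\lambda^{-1}h)\,X$, whose norm is at most
$C|h|_*$. This proves the first claim.

The bound on $M$ follows from $G\le\ell\le\lambda$, and the formula for $XM$
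from $X(G\circ\varphi^s)=\lambda\,\partial_s(G\circ\varphi^s)$ and an
integration by parts. Next, since $re^{-r}\le1-e^{-r}\le r$, we have
$|\partial G/\partial p_\sB|\le2G^{1/2}$, $0\le\ell\,\partial G/\partial\ell\le G$,
and $G\le2H$. So $|DG\,h|\le CG^{1/2}|h|_*$. The first claim and the
Cauchy--Schwarz inequality now give
$|D\bar G\,h|+\lambda|DM\,h|\le C\bar G^{1/2}|h|_*$.
\end{proof}

\subsection{The drift condition}

\begin{proposition}\label{t:drift}
Let $k<k_*$ and $0<\theta<1/T_{\max}$. Then {\rm (DV3)} holds with
$W=\min(H^\sigma,\lambda)$ and a function $V$ such that $V-\theta H$ is bounded.
\end{proposition}

\begin{proof}
Take $\ell=\lambda$. Since $G\ge\frac12\min(\ell,|p_\sB|^2)$,
Proposition~\ref{t:observe} with $\delta=\frac12$ gives $\bar G\ge cW$ on
$\{H\ge2\}$.

The function $M$ need not be twice differentiable, so we mollify it in the bath
momenta. Let $\rho$ be a smooth probability density on the unit ball of
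$\R^\sB$, with compact support, and let
$\tilde M(q,p)=\int M(q,p-z)\rho(z)\,dz$. Then,
\[
X\tilde M(q,p)=\int\bigl[\bar G-G+z\cdot\nabla_qM\bigr](q,p-z)\,\rho(z)\,dz .
\]
By Lemma~\ref{t:average}, $\bar G^{1/2}$ is uniformly Lipschitz in $p$, and
$|\nabla_qM|\le C\bar G^{1/2}$. Using also $G\le|p_\sB|^2$, we get,
\[
X\tilde M\ge\tfrac12\bar G-2|p_\sB|^2-C .
\]
Moreover $\nabla_pM$ is bounded because $\bar G\le\lambda$, so
$\partial_b\tilde M$ and $\partial_b^2\tilde M$ are bounded. For
$V=\theta H-\eps\tilde M$ with $0<\eps<\theta$, it follows that,
\[
\clH(V)\le-\frac\eps2\bar G+2\eps|p_\sB|^2
-\sum_b\gamma_b\theta(1-\theta T_b)p_b^2+C(1+|p_\sB|).
\]
For small $\eps$ the right-hand side is at most $-cW+C$. Since $\sigma>0$, the
function $W$ tends to infinity, and (DV3) follows.
\end{proof}

\section{Separability and the Spectral Gap}\label{s:sep}

\subsection{Regularity of the semigroup}

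The force $f$ is in general only $C^1$, so H\"ormander's theorem is not
available. The next two propositions hold for all $k>1$, and are proved in the
Appendix.

\begin{proposition}\label{t:regular}
Let $v=e^{\theta H}$ with $0\le\theta<1/T_{\max}$.
\begin{enumerate}
\item $P^tv\le e^{Ct}v$, and for $t>0$ the map $x\mapsto P^t(x,\cdot)$ is
continuous in the norm $\|\cdot\|_v$.
\item If $\nu\ne0$ is a finite real measure with $\nu(\state)=0$, then
$\|\nu P^j\|_\TV<\|\nu\|_\TV$ for some integer $j$.
\end{enumerate}
\end{proposition}

As in \cite{HM}, we move from $L_2^\beta$ to the Lebesgue space $L_2$. Put
$\alpha=\beta/2$ and $\alpha_b=1/T_b-\alpha>0$. The operator $P^t$ on
$L_2^\beta$ is unitarily equivalent to $S^t:=e^{-\alpha H}P^te^{\alpha H}$ on
$L_2$. The generator and its adjoint become,
\begin{equation}
\begin{aligned}
\clL&=X+\sum_b\gamma_bT_b(\partial_b-\alpha_bp_b)(\partial_b+\alpha p_b),\\
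\clL^*&=-X+\sum_b\gamma_bT_b(\partial_b-\alpha p_b)(\partial_b+\alpha_bp_b).
\end{aligned}
\label{e:L}
\end{equation}

\begin{proposition}\label{t:core}
The operator $S^t$ has norm at most $e^{Ct}$ on $L_1$, $L_2$ and $L_\infty$,
and $\{S^t\}$ is strongly continuous on $L_2$. Its generator is $\clL$, with
domain $\{\psi\in L_2:\clL\psi\in L_2\}$, and $C_c^\infty$ is a core. The
adjoint of the generator is $\clL^*$, with the corresponding domain.
\end{proposition}

\subsection{Truncation and finite-rank approximation}

The next result is the truncation argument of \cite{KM}, applied to $P^t$. It is
carried over to $L_2$ by interpolation of compactness, as in \cite{Kras}.

\begin{proposition}\label{t:separable}
Let $v=e^{\alpha H}$ and $t>0$.
\begin{enumerate}
\item For every compact set $K$, the operator $\ind_KS^t$ is compact on $L_2$.
\item The kernel $P^t$ is $v$-separable if and only if $P^tv/v\to0$ at
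infinity. In that case $S^t$ is compact on $L_2$.
\item If {\rm (DV3)} holds with $V-\alpha H$ bounded, then $P^t$ is
$v$-separable.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) We may take $K$ to be a cube. Divide it into small cubes, and let $\Pi$
replace a function by its mean on each of them, and by zero outside $K$. By
Proposition~\ref{t:regular}, $x\mapsto S^t(x,\cdot)$ is uniformly continuous on
$K$ in total variation. So the $L_\infty$ operator norm of $\ind_KS^t-\Pi S^t$
tends to zero with the mesh. Its $L_1$ operator norm is at most $2e^{Ct}$. By the
Riesz--Thorin theorem, the finite-rank operators $\Pi S^t$ converge to
$\ind_KS^t$ in $L_2$ operator norm.

(ii) A kernel \eqref{e:HMM} maps $v$ to a bounded function, so the condition is
necessary. Conversely, given $\eps>0$, choose a compact $K$ outside which
$P^tv+v(0)\le\eps v$. Let $C_0=K^c$, and let $\nu_0$ be the unit mass at the
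origin. Partition $K$ into finitely many sets $C_i$ on which $P^t(x,\cdot)$
varies by at most $\eps$ in $\|\cdot\|_v$. Pick $x_i\in C_i$, and let $\nu_i$ be
$P^t(x_i,\cdot)$ conditioned on a sufficiently large ball. The resulting kernel
\eqref{e:HMM} is within $2\eps$ of $P^t$.

The $L_\infty$ operator norm of $\ind_{K^c}S^t$ is at most $\sup_{K^c}P^tv/v$.
Interpolating with the $L_1$ bound, and using (i), shows that $S^t$ is compact.

(iii) Since $W$ tends to infinity, for every $\Lambda>0$ there is $C_\Lambda$
with $\clD e^V\le-\Lambda e^V+C_\Lambda$. It\^o's formula and Fatou's lemma give
$P^te^V\le e^{-\Lambda t}e^V+C_\Lambda/\Lambda$. As $\Lambda$ is arbitrary and
$e^V$ is comparable to $v$, we get $P^tv/v\to0$.
\end{proof}

\subsection{Ergodicity}

Let $\mathcal M$ be either the space of complex measures with
$\|\nu\|_v<\infty$, where $v=e^{\theta H}$ and $0<\theta<1/T_{\max}$, or the
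space of measures $g\,e^{-\beta H}dx$ normed by $\|g\|_{L_2^\beta}$. In the first
case a $v$-separable kernel acts compactly on $\mathcal M$. In the second,
$\nu\mapsto\nu P^t$ is the adjoint of $P^t$ on $L_2^\beta$. So the following
standard argument gives all the exponential bounds stated in the Introduction.

\begin{proposition}\label{t:ergodic}
Suppose that $P^1$ has essential spectral radius less than $1$ on $\mathcal M$.
Then there is a unique invariant probability measure $\pi$, it belongs to
$\mathcal M$, and
$\|\nu P^t-\nu(\state)\pi\|_{\mathcal M}\le Ce^{-ct}\|\nu\|_{\mathcal M}$.
\end{proposition}

\begin{proof}
Let $\mathcal F$ be the finite-dimensional spectral subspace for the eigenvalues
of modulus at least $1$. On the complementary spectral subspace the powers of
$P^1$ decay geometrically, so its elements have total mass zero.

Since $P^1$ contracts total variation, it is diagonalizable on $\mathcal F$, with
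eigenvalues of modulus one. A sequence of its powers therefore converges to the
identity on $\mathcal F$, and $\|\nu P^j\|_\TV=\|\nu\|_\TV$ for all
$\nu\in\mathcal F$ and all $j$. As $\mathcal F$ is closed under conjugation,
Proposition~\ref{t:regular}~(ii) shows that $\nu\mapsto\nu(\state)$ is injective
on $\mathcal F$.

Because $\mathcal M$ contains a probability measure $\nu$, the space
$\mathcal F$ is spanned by one measure $\pi$ of mass one. Each $P^t$ preserves
$\mathcal F$ and total mass, so it fixes $\pi$, and $\pi=\lim_j\nu P^j$ is
positive. The bound follows since the $P^t$, $t\le1$, are uniformly bounded.
Uniqueness follows from Proposition~\ref{t:regular}~(ii).
\end{proof}

\subsection{The critical exponent}

At $k=k_*$ the dissipation guaranteed by Proposition~\ref{t:observe} is only of
order one, like the power supplied by the noise, and (DV3) is lost. We use
instead an $L_2$ version of the drift condition. The reason for the gap is that
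the interior shifts $p_\sB$ by an amount of order one, almost independently of
$p_\sB$ itself, and a Gaussian law cannot be invariant under such shifts.

In this subsection $\ell=1$ in \eqref{e:GM}. We write $x=(y,z)$ with $z=p_\sB$,
and $Y:=\bar G-G$. Thus $G=1-e^{-|z|^2}$ and $|Y|\le1$.

\begin{lemma}\label{t:shift}
Let $k=k_*$, and let $\Gamma$ be a nondegenerate centered Gaussian law on
$\R^\sB$. Then $\liminf_{|y|\to\infty}\int Y(y,z)\,\Gamma(dz)>0$.
\end{lemma}

\begin{proof}
It suffices to show that every sequence $y_j\to\infty$ has a subsequence along
which the integral has a positive limit. Let $D_j(s,z)=p_\sB(\varphi^s(y_j,z))$.
By Lemma~\ref{t:average}, $D_j$ is Lipschitz in $z$, uniformly in $j$ and
$s\in[0,1]$. Since $\sigma=0$, we may assume by Proposition~\ref{t:observe}~(i)
that $m(y_j,0)$ has a limit in $(0,\infty]$.

If the limit is infinite, Proposition~\ref{t:observe}~(ii) shows that
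$|D_j(\cdot,0)|\to\infty$ in measure. Then $\bar G(y_j,z)\to1$ for every $z$, and
the integral tends to $1-\Gamma(G)>0$.

If the limit is finite, $D_j(\cdot,0)$ is bounded in $C^1$. Along a subsequence
it converges uniformly to a function $D$, and $D\not\equiv0$ by
Proposition~\ref{t:observe}~(ii). Fix $z$, and let $(q,p)$ and $(\hat q,\hat p)$
be the orbits of $(y_j,0)$ and $(y_j,z)$, with frequencies $\lambda$ and
$\hat\lambda=\lambda(1+o(1))$. For $b\in\sB$ the derivative
$p_b'=-\lambda^{-1}(\nabla U)_b$ is bounded. Hence,
\[
|f(q_b)|\le C\lambda+CH^{1/2k}=o\bigl(H^{(2k-1)/2k}\bigr),
\qquad\hbox{so that}\qquad f'(q_b)=o(\lambda^2).
\]
Lemma~\ref{t:average} gives $|\hat q-q|=O(1/\lambda)$. Therefore
$(\nabla U)_b(\hat q)-(\nabla U)_b(q)=o(\lambda)$, and $\hat p_b'-p_b'\to0$
uniformly on $[0,1]$. This shows that $D_j(s,z)\to z+D(s)$, and the integral
converges to,
\[
\int_0^1\!\!\int\bigl(e^{-|z|^2}-e^{-|z+D(s)|^2}\bigr)\,\Gamma(dz)\,ds .
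\]
This is positive, because $\int e^{-|z+D|^2}\Gamma(dz)$ is a centered Gaussian
function of $D$.
\end{proof}

\begin{proposition}\label{t:critical}
Let $k=k_*$ and $T>0$. If $\max_b|T_b-T|+|\beta-1/T|$ is small enough, then $S^1$
has essential spectral radius less than $1$ on $L_2$.
\end{proposition}

\begin{proof}
Constants are uniform for parameters near $T_b=1/\beta=T$. Let
$\varkappa=\max_b|\alpha-\alpha_b|$, which vanishes at that point, and,
\[
\clQ(u):=\sum_b\gamma_bT_b\bigl\|(\partial_b+\sqrt{\alpha\alpha_b}\,p_b)u\bigr\|^2 .
\]
For fixed $y$ this is the form of a harmonic oscillator in $z$, with lowest
eigenvalue zero. Let $\Pi$ be the projection onto its ground state, and let
$\Gamma$ be the Gaussian law whose density is the square of that state. Then,
\begin{equation}
\|u-\Pi u\|^2\le C\clQ(u),\qquad
\bigl\||z|u\bigr\|^2\le C\bigl(\clQ(u)+\|u\|^2\bigr).
\label{e:osc}
\end{equation}

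Take a real $\psi\in C_c^\infty$, and let $u=e^{\eps M}\psi$ with $0<\eps<1$.
Integrating by parts in \eqref{e:L}, and using $XM=Y$,
\begin{align*}
\langle\clL\psi,e^{2\eps M}\psi\rangle
={}&-\clQ(u)-\eps\int Yu^2\\
&+\sum_b\gamma_bT_b\int\Bigl[\tfrac12(\sqrt\alpha-\sqrt{\alpha_b})^2
+\eps^2(\partial_bM)^2-\eps(\alpha-\alpha_b)p_b\,\partial_bM\Bigr]u^2 .
\end{align*}
Since $\partial_bM$ is bounded, the bracket is at most
$C\eps^2+C\varkappa^2(1+|z|^2)$. By \eqref{e:osc}, for small $\varkappa$ the
second line is at most $\frac14\clQ(u)+C(\eps^2+\varkappa^2)\|u\|^2$.

Let $\bar Y(y)=\int Y(y,z)\Gamma(dz)$. We have
$\int Y(\Pi u)^2=\int\bar Y(\Pi u)^2$, and so,
\[
\eps\Bigl|\int(Y-\bar Y)u^2\Bigr|\le4\eps\|u\|\,\|u-\Pi u\|
\le\tfrac14\clQ(u)+C\eps^2\|u\|^2 .
\]
Apply Lemma~\ref{t:shift} to the law $\Gamma$ at $T_b=1/\beta=T$. Since $\Gamma$
depends continuously on the parameters in total variation, there are
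$c_1\in(0,1]$ and $\rho<\infty$ such that
$\bar Y\ge c_1-2\,\ind\{|y|\le\rho\}$ for all nearby parameters. Altogether,
\[
\langle\clL\psi,e^{2\eps M}\psi\rangle\le-\tfrac12\clQ(u)
-(c_1\eps-C\eps^2-C\varkappa^2)\|u\|^2+2\eps\int_{|y|\le\rho}u^2 .
\]
Fix $\eps$, and then require $\varkappa$ to be small, so that the coefficient
$c_1\eps-C\eps^2-C\varkappa^2$ is at least $c_1\eps/2$. By \eqref{e:osc}, the
part of the last integral where $|z|$ is large is absorbed by the negative terms.
We obtain a compact set $K$ such that,
\[
\langle\clL\psi,e^{2\eps M}\psi\rangle\le-c\|e^{\eps M}\psi\|^2+C\|\ind_K\psi\|^2 .
\]

By Proposition~\ref{t:core} this extends to all real $\psi$ in the domain of
$\clL$. Since $M$ is bounded, Gronwall's inequality gives, for every
$\psi\in L_2$,
\[
\|S^t\psi\|^2\le Ce^{-2ct}\|\psi\|^2+C\int_0^t\|\ind_KS^s\psi\|^2\,ds .
\]
This is an inequality of Doeblin--Fortet type; cf.\ \cite{Hen}. Along a weakly
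null sequence of unit vectors the integral tends to zero, by
Proposition~\ref{t:separable}~(i) and dominated convergence. So the essential
norm of $S^t$ is at most $Ce^{-ct}$, and the result follows.
\end{proof}

\section{Breathers and the Essential Spectrum}\label{s:breather}

From now on $k\ge k_*$. Following \cite{HM}, we look for approximate
eigenfunctions supported on breather states. For $k\le3/2$ the neighbors of the
breather do not oscillate with small amplitude, and $f$ is too rough for repeated
averaging. We avoid any expansion by working around an exact periodic orbit.

\subsection{A periodic orbit}

Fix a site $o$ in layer $n$. Let $d_i$ be the distance from $o$ to $i$, and
$\kappa_i\ge1$ the number of shortest paths between them. Call a function
\emph{antiperiodic} if it changes sign under translation by $\pi$.

If $\zeta$ solves $\zeta''+f(\zeta)=0$, then so does $a\zeta(a^{k-1}\cdot)$ for
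$a>0$. So there is an even solution $\zeta_0$ with least period $2\pi$, and it is
antiperiodic. Let $\zeta_{d+1}$ be the antiperiodic solution of
$\zeta_{d+1}''=\zeta_d$. For a large amplitude $A$, put,
\[
\omega=A^{k-1},\qquad\tau=2\pi/\omega,\qquad a_i=A\omega^{-2d_i}.
\]
The orbit is obtained by the continuation method of MacKay and Aubry \cite{MA}.

\begin{lemma}\label{t:orbit}
For large $A$, the Hamiltonian equations have a $\tau$-periodic solution
$q_i^*(t)=a_iZ_i(\omega t)$, where $Z_i\to\kappa_i\zeta_{d_i}$ in $C^2$ as
$A\to\infty$.
\end{lemma}

\begin{proof}
With $q(t)=AQ(\omega t)$ and $\eps=\omega^{-2}$, the equations read
$Q_i''+f(Q_i)=\eps(\Delta Q)_i$. We solve them among even antiperiodic $C^2$
functions. For $\eps=0$ we have the solution $Q_o=\zeta_0$, $Q_i=0$ for $i\ne o$.
The linearization is $\partial^2$ at sites $i\ne o$, which is invertible. At $o$
it is $\partial^2+f'(\zeta_0)$, which has index zero. It is injective, because
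the even solutions of the linearized equation are multiples of the non-periodic
function $\zeta_0(s)+(k-1)s\zeta_0'(s)$. The implicit function theorem gives a
solution for small $\eps$.

For $i\ne o$ we have $Q_i\to0$, so $\|f(Q_i)\|_\infty=o(\|Q_i\|_\infty)$, and the
equation gives $\|Q_i\|_{C^2}\le C\eps\sum_{j\sim i}\|Q_j\|_\infty$. Iterating,
$\|Q_i\|_{C^2}=O(\eps^{d_i})$. Now divide the $i$th equation by $\eps^{d_i}$. In
the limit only the neighbors with $d_j=d_i-1$ contribute, and the claim follows
by induction on $d_i$.
\end{proof}

Let $p^*=\dot q^*$, and let $H^*$ be the energy of the orbit. Since $d_b\ge n$
for $b\in\sB$,
\begin{equation}
|p_i^*|\le CA/\omega,\quad|\dot p_i^*|\le CA\quad(i\ne o),
\qquad\quad|p_b^*|\le CA^{k\sigma}\quad(b\in\sB).
\label{e:pstar}
\end{equation}
Call a site $i\ne o$ \emph{stiff} if $a_i\to\infty$, and \emph{soft} otherwise.
Stiff sites exist only if $k<3/2$. At a soft site $a_i\to\bar a_i\in\{0,1\}$.
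Bath sites are soft, with $\bar a_b=0$.

For a stiff site, let $\omega_i^2$ be the time average of $f'(q_i^*)$. By
Lemma~\ref{t:orbit}, $\omega_i$ is comparable to $a_i^{k-1}$. So
$\omega_i\to\infty$, $\omega_i/\omega\to0$, and $f'(q_i^*)\le C\omega_i^2$. We
will use the classical Courant--Snyder invariant of Hill's equation.

\begin{lemma}\label{t:Hill}
For each stiff site there is a quadratic form $e_i(t,\xi,\eta)$ in $(\xi,\eta)$,
$C^1$ and $\tau$-periodic in $t$, which is constant along solutions of
$\dot\xi=\eta$, $\dot\eta=-f'(q_i^*(t))\xi$, and satisfies
$e_i=(1+o(1))(\omega_i^2\xi^2+\eta^2)$ uniformly.
\end{lemma}

\begin{proof}
Let $\Lambda(t)$ be the fundamental matrix in the variable
$w=(\omega_i\xi,\eta)$, and let $\mu=\omega_i\tau\to0$. Then $\det\Lambda=1$,
$\Lambda(t)=I+O(\mu)$ on $[0,\tau]$, and
$\Lambda(\tau)=I+\mu\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)+O(\mu^2)$.
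The form $e(w)=\mu^{-1}\det(\Lambda(\tau)w,w)=(1+O(\mu))|w|^2$ is invariant under
$\Lambda(\tau)$. Take $e_i=e(\Lambda(t)^{-1}w)$.
\end{proof}

\subsection{Motion near the orbit}

At the central site we use the coordinates
$(q_o,p_o)=(r\zeta_0(\vartheta),r^k\zeta_0'(\vartheta))$, with $r>0$ and
$\vartheta\in\R/2\pi\mathbb Z$. Let $h_0$ be the constant
$\frac12\zeta_0'^2+\frac1{2k}|\zeta_0|^{2k}$. A direct computation gives,
\begin{equation}
\frac{p_o^2}2+\frac{|q_o|^{2k}}{2k}=h_0r^{2k},\qquad
dq_o\,dp_o=2kh_0r^k\,dr\,d\vartheta,\qquad
X\vartheta=r^{k-1}-\frac{\zeta_0(\vartheta)(\Delta q)_o}{2kh_0r^k}.
\label{e:angle}
\end{equation}
Along the orbit, $r^*=A(1+o(1))$ and $\dot\vartheta^*=\omega(1+o(1))$, and
$\vartheta^*$ winds once per period. So for a state with $A/2<r<2A$ there is a
unique $s\in\R/\tau\mathbb Z$ with $\vartheta^*(s)=\vartheta$. We compare the
state with the orbit at this time, setting,
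\[
\xi=q-q^*(s),\qquad\eta=p-p^*(s),\qquad e_i=e_i(s,\xi_i,\eta_i)\ \hbox{ for stiff $i$}.
\]

For a soft site, let $g_i=\bar a_i\kappa_i\zeta_{d_i}$, and let $\bar f_i(\xi)$
be the mean over $u$ of $f(\xi+g_i(u))$. This is an odd increasing function. The
function $f(\xi+g_i(u))-f(g_i(u))-\bar f_i(\xi)$ has mean zero in $u$. Let
$\Theta_i(u,\xi)$ be its primitive in $u$ vanishing at $u=0$, which is periodic
and $C^1$, and put,
\[
\tilde\eta_i=\eta_i+\omega^{-1}\Theta_i(\omega s,\xi_i).
\]
At bath sites $\tilde\eta_b=\eta_b$. For each connected component $\sC$ of the
set of soft sites, define,
\[
E_\sC=\sum_{i\in\sC}\Bigl(\tfrac12\tilde\eta_i^2+\int_0^{\xi_i}\bar f_i
-\tfrac12\xi_i\bigl(\Delta(\xi\ind_\sC)\bigr)_i\Bigr),\qquad E=\sum_\sC E_\sC .
\]
The function $E$ of the soft variables $(\xi_i,\tilde\eta_i)$ does not depend on
$A$. It dominates a positive definite quadratic form, since the graph is
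connected and $o$ is not soft.

\begin{lemma}\label{t:motion}
Fix $R<\infty$, and let $\mathcal R$ be the set of states with $A/2<r<2A$ at
which $|H-H^*|$, $E$ and all the $e_i$ are at most $R$. As $A\to\infty$,
uniformly on $\mathcal R$:
\begin{enumerate}
\item $r=r^*(s)+O(\omega^{-2})$. Also
$(\vartheta,H,(\xi_i,\eta_i)_{\rm stiff},(\xi_i,\tilde\eta_i)_{\rm soft})$ are
coordinates on $\mathcal R$, restricted only by the bounds involving $R$, in which
Lebesgue measure has density $(1+o(1))/\omega$.
\item $XE_\sC=o(1)$ for each $\sC$.
\item $|Xe_i|\le C(e_iE)^{1/2}+o(1)$ for each stiff $i$, with $C$ independent of
$R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The constants in $O(\cdot)$ may depend on $R$. For $i\ne o$, the variables
$\xi_i,\eta_i$ are $O(1)$. Holding them and $\vartheta$ fixed,
$\partial_rH=2kh_0r^{2k-1}+O(A)$ for $A/2<r<2A$. For $i\neq o$ we have
$a_i^{2k-1}\le A^{(3-2k)(2k-1)}\le A$, so the derivatives of $H$ in $q_i$ and
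$p_i$ are $O(A)$. Hence $H-H^*=O(A)$ at $r=r^*(s)$. It follows that each value
of $H$ within $R$ of $H^*$ is attained exactly once, with
$r-r^*(s)=O(A^{2-2k})=O(\omega^{-2})$. The changes of variable at the sites
$i\ne o$ are shears, so \eqref{e:angle} gives the density. This proves (i).

In particular $\xi_o=O(\omega^{-2})$. Comparing \eqref{e:angle} at the state and
on the orbit gives $X\vartheta-\dot\vartheta^*(s)=O(A^{-k})$, and so,
\[
Xs=1+O(A^{-1}\omega^{-2}).
\]
Together with \eqref{e:pstar}, this yields for $i\ne o$,
\begin{equation}
X\xi_i=\eta_i+O(\omega^{-3}),\qquad
X\eta_i=f(q_i^*)-f(q_i^*+\xi_i)+(\Delta\xi)_i+O(\omega^{-2}).
\label{e:dev}
\end{equation}
Note that $\xi_j=O(1/\omega_j)$ at stiff sites, so $\xi_j=o(1)$ whenever $j$ is
not soft.

For $i\in\sC$ we have $q_i^*=g_i(\omega s)+o(1)$. By \eqref{e:dev} and the
definition of $\Theta_i$,
\[
X\xi_i=\tilde\eta_i+o(1),\qquad
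X\tilde\eta_i=-\bar f_i(\xi_i)+\bigl(\Delta(\xi\ind_\sC)\bigr)_i+o(1).
\]
Up to $o(1)$ these are Hamilton's equations for $E_\sC$, which proves (ii).

For stiff $i$ we have $k<3/2$, so $f'$ is globally H\"older of order $2k-2$, and
$f(q_i^*+\xi_i)-f(q_i^*)-f'(q_i^*)\xi_i=O(|\xi_i|^{2k-1})=o(1)$. By
Lemma~\ref{t:Hill},
\[
Xe_i=\partial_te_i\,(Xs-1)+\partial_\xi e_i\,(X\xi_i-\eta_i)
+\partial_\eta e_i\,\bigl(X\eta_i+f'(q_i^*)\xi_i\bigr).
\]
Here $\partial_te_i$ and $\partial_\xi e_i$ are $O(\omega_i)$, so the first two
terms are $o(1)$. In the third, $|\partial_\eta e_i|\le Ce_i^{1/2}$, and by
\eqref{e:dev} the other factor is $o(1)$ plus the sum of $\xi_j$ over the soft
neighbors of $i$. This proves (iii).
\end{proof}

\subsection{Approximate eigenfunctions}

\begin{proposition}\label{t:modes}
If $k=k_*$, then $\clL$ does not have compact resolvent. If $k>k_*$, then $\clL$
has a singular sequence, and for a chain so does $\clL^*$.
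\end{proposition}

\begin{proof}
Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$, and supported in
$[-2,2]$. Let $J=\alpha E$ and $R\ge1$. For $A/2<r<2A$ define,
\[
\psi=e^{-J}\,\Xi,\qquad
\Xi=\chi\Bigl(\frac JR\Bigr)\chi\Bigl(\frac{H-H^*}R\Bigr)
\prod_{i\ \rm stiff}\chi\Bigl(\frac{e_i}{R^2}\Bigr),
\]
and set $\psi=0$ elsewhere. We apply Lemma~\ref{t:motion} with a larger value of
$R$. For large $A$, part (i) shows that $\psi$ is $C^1$ with compact support. It
is smooth in $p_\sB$, so it lies in the domain of $\clL$. Below, $C$ is
independent of $R$ and $A$, and $o(1)$ refers to $A\to\infty$ with $R$ fixed.

Since $XH=0$, parts (ii) and (iii) of the lemma give
$|X\psi|\le CR^{-1}J^{1/2}e^{-J}+o(1)$. Next, $s$ and the $e_i$ do not depend on
$p_b$, while $\partial_bJ=\alpha\eta_b$ and $p_b=\eta_b+p_b^*$. So,
\[
(\partial_b+\alpha p_b)\psi=e^{-J}(\partial_b+\alpha p_b^*)\,\Xi .
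\]
Each derivative of $\Xi$ carries a factor $1/R$, and $\eta_b^2\le CJ$. By
\eqref{e:L} and \eqref{e:pstar}, on the support of $\psi$,
\[
|\clL\psi|\le C\bigl(R^{-1}+A^{k\sigma}\bigr)(1+J)e^{-J}+o(1).
\]

We integrate in the coordinates of Lemma~\ref{t:motion}~(i). For each
$\vartheta$, the variable $H$ ranges over an interval of length $4R$, and each
stiff pair over an ellipse of area comparable to $R^2/\omega_i$. The
corresponding cutoffs equal $1$ on a fixed fraction of these sets. In the soft
variables, $\int(1+J)^2e^{-2J}$ and $\int_{J\le1}e^{-2J}$ are finite positive
constants. Therefore,
\begin{equation}
\|\clL\psi\|\le\bigl(C(R^{-1}+A^{k\sigma})+o(1)\bigr)\|\psi\| .
\label{e:mode}
\end{equation}

As $A\to\infty$ the support of $\psi$ leaves every compact set, so
$\psi/\|\psi\|$ tends weakly to zero. If $\sigma=0$ these unit vectors are
bounded in graph norm, so the resolvent is not compact. If $\sigma<0$, letting
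$A\to\infty$ and then $R\to\infty$ gives a singular sequence.

For a chain, the soft sites form two components $\sC_0\ni0$ and $\sC_N\ni N$.
Take $J=\alpha_0E_{\sC_0}+\alpha_NE_{\sC_N}$ instead. Then $XJ=o(1)$ and
$\partial_bJ=\alpha_b\eta_b$, and the same computation gives \eqref{e:mode} for
$\clL^*$.
\end{proof}

\appendix
\begin{center}\Large\bf Appendix\end{center}

\section{Proof of Proposition~\ref{t:regular}}\label{a:regular}

For a continuous path $w\colon[0,t]\to\R^\sB$ with $w(0)=0$, let $F(x,w)$ be the
solution of \eqref{e:SDE} at time $t$, with $w$ in place of the Brownian motions.
Subtracting $\sqrt{2\gamma_bT_b}\,w_b$ from $p_b$ gives an ordinary differential
equation, $C^1$ in the state, along which $|\dot H|\le C_wH$. So $F$ is defined
everywhere, it is $C^1$ in $(x,w)$, and $F(\cdot,w)$ is a diffeomorphism of
$\state$.

The bound $P^tv\le e^{Ct}v$ follows from
$\clH(\theta H)=\sum_b\gamma_b\theta\,(T_b-(1-\theta T_b)p_b^2)\le C$. Applied
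with a larger $\theta$, it shows that $v$ is uniformly integrable under
$P^t(x,\cdot)$ for $x$ in a compact set. For (i) it is thus enough to prove
continuity in total variation. We use the stratification method of \cite{DLSm}.

First, $D_wF$ maps the smooth paths onto $\state$. A covector that annihilates
the range gives a solution of the adjoint equation,
\[
\dot y=\nabla^2U(q)\,z,\qquad\dot z_i=-y_i+\ind_\sB(i)\gamma_iz_i ,
\]
with $z\equiv0$ on layer $0$. If $z\equiv0$ on layers $0,\dots,l$, then $y\equiv0$
there by the second equation, and $z\equiv0$ on layer $l+1$ by the first. So the
covector is zero.

Fix $x_0$ and $w_0$, and choose a finite-dimensional space $\mathcal E$ of smooth
paths that $D_wF(x_0,w_0)$ maps bijectively onto $\state$. Write $w=w'+e$, where
$e$ is the Cameron--Martin projection of $w$ onto $\mathcal E$. This projection
is continuous. Under Wiener measure $w'$ and $e$ are independent, and $e$ has a
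Gaussian density. For $(x,w)$ in a neighborhood of $(x_0,w_0)$, the map
$e\mapsto F(x,w'+e)$ is a diffeomorphism onto its image.

Weight Wiener measure by a bounded continuous function $\chi\ge0$ supported in
the corresponding neighborhood of $w_0$. For fixed $w'$, the change of variables
formula shows that the image of the weighted law of $e$ has a density that is
pointwise continuous in $x$. By Scheff\'e's lemma and integration over $w'$, the
image of the weighted Wiener measure is continuous at $x_0$ in total variation. A
countable partition of unity on path space completes the proof of (i).

For (ii), use (i) to choose a ball $O$ about the origin such that
$\|P^1(x,\cdot)-P^1(y,\cdot)\|_\TV<2$ for $x,y\in O$. When $w=0$ we have
$\dot H=-\sum_b\gamma_bp_b^2$. A trajectory with $p_\sB\equiv0$ is Hamiltonian,
so $p\equiv0$ by Proposition~\ref{t:observe}~(ii), and then $\nabla U=0$ and
$q=0$. By LaSalle's principle $H$ decreases to $1$ along every noiseless
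trajectory, and by Dini's theorem it does so uniformly on compact sets. Since $F$
is continuous and Wiener measure has full support, for each compact $K$ there is
an integer $j$ with $P^{j}(x,O)>0$ on $K$. Hence
$\|P^{j+1}(x,\cdot)-P^{j+1}(y,\cdot)\|_\TV<2$ for $x,y\in K$. Choosing $K$ to
have positive mass under both the positive and the negative part of $\nu$ gives
(ii). \qed

\section{Proof of Proposition~\ref{t:core}}

The $L_\infty$ bound is Proposition~\ref{t:regular}~(i). Let
$\bar\gamma=\sum_b\gamma_b$. The diffeomorphism $F(\cdot,w)$ of
Appendix~\ref{a:regular} has Jacobian $e^{-\bar\gamma t}$. Its inverse solves
\eqref{e:SDE} with the drift reversed, driven by the time-reversed noise. If
$\hat P^t$ is the semigroup of that equation, then for $g,h\ge0$,
\[
\int g\,P^th\,dx=e^{\bar\gamma t}\int h\,\hat P^tg\,dx .
\]
The generator $-X+\sum_b\gamma_b(T_b\partial_b^2+p_b\partial_b)$ of $\hat P^t$
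maps $e^{-\alpha H}$ to a negative function, because $\alpha T_b<1$. So
$\hat P^te^{-\alpha H}\le e^{-\alpha H}$, which gives the $L_1$ bound. The $L_2$
bound follows by interpolation. For $\psi\in C_c^\infty$, It\^o's formula gives
$S^t\psi-\psi=\int_0^tS^s\clL\psi\,ds$. Hence the semigroup is strongly
continuous, and its generator extends $\clL|_{C_c^\infty}$.

The identification of the domain is a standard argument; cf.\
\cite[Section~5.2]{HN}. For real $\psi\in C_c^\infty$,
\begin{equation}
\langle\clL\psi,\psi\rangle\le-\sum_b\gamma_bT_b\|\partial_b\psi\|^2+C\|\psi\|^2 .
\label{e:energy}
\end{equation}
Now let $\psi$ be real, with $\psi,\clL\psi\in L_2$, and let $\chi_R=\chi(H/R)$
with $\chi$ as in Proposition~\ref{t:modes}. Since $X\chi_R=0$,
\begin{equation}
\clL(\chi_R\psi)=\chi_R\clL\psi+\sum_b\gamma_bT_b\Bigl[2\partial_b(\psi\,\partial_b\chi_R)
+\bigl((\alpha-\alpha_b)p_b\partial_b\chi_R-\partial_b^2\chi_R\bigr)\psi\Bigr].
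\label{e:comm}
\end{equation}
The functions $\partial_b\chi_R$, $\partial_b^2\chi_R$ and $p_b\partial_b\chi_R$
are bounded uniformly in $R\ge1$, and are supported in $\{H\ge R\}$. Mollify
$\chi_R\psi$ in all variables. The second-order part of $\clL$ has constant
coefficients and the rest has $C^1$ coefficients, so by Friedrichs' lemma the
commutator of $\clL$ with the mollifier, applied to $\chi_R\psi$, tends to zero
in $L_2$. Then \eqref{e:energy} and \eqref{e:comm} bound
$\|\partial_b(\chi_R\psi)\|$ uniformly in $R$, so $\partial_b\psi\in L_2$.

It follows from \eqref{e:comm} that $\chi_R\psi\to\psi$ in graph norm, and the
mollifications of $\chi_R\psi$ converge to it in graph norm. So the closure of
$\clL|_{C_c^\infty}$ has the stated domain. The same holds for $\clL^*$, and the
two closures are adjoint to each other. By \eqref{e:energy} both are dissipative
after subtracting a constant, so by the Lumer--Phillips theorem the closure of
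$\clL$ generates a semigroup. It must therefore coincide with the generator of
$\{S^t\}$, which extends it. \qed

\end{document}
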